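\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\HT}{\mathrm{HT}}
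\newcommand{\Of}{\cO^{\flat+}}
\newcommand{\ket}{\text{\rm k\'et}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

\title[The size of mod $p$ completed cohomology]{The size of the mod $p$ completed cohomology of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every Shimura variety and every prime $p$, we bound the Gelfand--Kirillov dimension of the completed cohomology with $\bF_p$-coefficients, in each degree below the middle, by an explicit Lie-theoretic exponent. This gives the exact order of growth of certain mod $p$ Betti numbers of Siegel varieties. The proof attaches to the cohomology a Higgs field on the Fargues--Fontaine curve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

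\subsection{Main result}

Fix a prime $p$. Calegari and Emerton \cite{CE} predicted that the completed cohomology of a Shimura variety is small below the middle degree. In this paper we ask how small it is, allowing torsion coefficients.

Let $(\G,\mathsf X)$ be a Shimura datum with $\G$ adjoint, and $\mathsf X^+$ a component of $\mathsf X$. Put $d=\dim_\bC\mathsf X$, $\g=\operatorname{Lie}\G$ and $r=\dim\g$. Let $\Gamma\subset\G(\bQ)$ be a neat arithmetic subgroup preserving $\mathsf X^+$, not necessarily a congruence subgroup. Choose a uniform open subgroup $K$ of $\G(\bQ_p)$ inside the closure of $\Gamma$, and set
\[
K_m=K^{p^m},\qquad X_m=(\Gamma\cap K_m)\backslash\mathsf X^+,\qquad
\tilde H^i=\varinjlim_m H^i(X_m,\bF_p).
\]
The dual of $\tilde H^i$ is a finitely generated $\bF_p[[K]]$-module. The \emph{Gelfand--Kirillov dimension} $\dim\tilde H^i$ is the Krull dimension of its associated graded module. It is at most $r$.

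Let $\Fl$ be the flag variety of the Hodge cocharacter. For $\xi\in\g_\bC$, let $\Fl^\xi\subset\Fl$ consist of the parabolic subalgebras containing $\xi$. The elements $\xi$ with $\dim\Fl^\xi\geq d-i$ form a closed cone. We write $S_i\subset\g$ for the intersection of its Galois conjugates, which is defined over $\bQ$.

Let $L$ be the centralizer of the semisimple part of $\xi$. The group $W_L=N_\G(L)/L$ acts on the center $\z$ of $\operatorname{Lie}L$. Let $\nu(\xi)$ be the smallest possible sum of the degrees of a homogeneous system of parameters of $\bC[\z]^{W_L}$. For a reflection group, this is the sum of the fundamental degrees. Define
\begin{equation}\label{eq-e}
e(\xi)=\tfrac12\dim(\G\cdot\xi)+\nu(\xi),\qquad e_i=\max_{\xi\in S_i(\bC)}e(\xi).
\end{equation}

\begin{theorem}\label{thm-main}
For every $i<d$, we have $\dim\tilde H^i\leq e_i$ and
\[
\dim_{\bF_p}H^i(X_m,\bF_p)=O(p^{me_i}).
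\]
\end{theorem}

There is no condition on $p$, on the ramification of $\G$, or on the type of the Shimura variety, which need not be compact.

\begin{corollary}\label{cor-ex}
Let $i<d$, and let $E$ be a totally real field.
\begin{enumerate}
\item For ball quotients of dimension $d$ defined by a unitary group over $E$, we have $\dim\tilde H^i\leq[E:\bQ]\,i(d+1)$.
\item For quadratic spaces over $\bQ$ of signature $(d,2)$ with $d\geq3$, and for $i<d/2$, we have $\dim\tilde H^i\leq\lfloor i/2\rfloor(d+2)$.
\item If $\G$ is absolutely simple of type $\mathrm E_6$ \textup{(}resp.\ $\mathrm E_7$\textup{)}, then $\tilde H^i$ has codimension at least $23$ \textup{(}resp.\ $35$\textup{)}.
\end{enumerate}
\end{corollary}

For symplectic groups the method gives slightly more than \eqref{eq-e}, and we can show that the result is optimal.

\begin{theorem}\label{thm-Siegel}
Let $k\geq1$, $g\geq k^2+8k$ and $i=kg-\binom k2$. The principal congruence subgroups of $\mathrm{Sp}_{2g}(\bZ)$ satisfy
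\[
\dim_{\bF_p}H^i(\Gamma(4p^m),\bF_p)\asymp p^{2kgm}\qquad(m\to\infty).
\]
\end{theorem}

A much weaker by-product is the strict inequality in \cite[Conj.~1.5]{CE}.

\begin{corollary}\label{cor-CE}
For $i<d$, the completed homology $\varprojlim_mH_i(X_m,\bZ_p)$ has codimension greater than $d-i$ over $\bZ_p[[K]]$.
\end{corollary}

\begin{remark}
The completed cohomology of an arbitrary Shimura datum is a finite sum of representations induced from ones of the above kind; see \cite[Sec.~6.2]{LP}. So the resulting bounds on codimension hold for all Shimura data.
\end{remark}

\begin{remark}
Scholze \cite{S3} proved that the codimension is at least $d-i$ in Hodge type. His vanishing theorem was extended by Hansen--Johansson \cite{HJ}, Rodr\'iguez Camargo \cite{RC} and He \cite{He}. Lan and Pan \cite{LP} showed that a nonzero ideal of the center of $U(\g)$ kills the locally analytic vectors below the middle degree; their paper is our starting point. Pan \cite{Pan} then obtained codimension at least $3(d-i)$ for Hilbert modular varieties. These last two results require inverting $p$. For Hilbert modular varieties $e_i=3i$, so Theorem \ref{thm-main} contains the torsion version of Pan's bound.
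\end{remark}

\begin{remark}
The exponent in Corollary \ref{cor-ex}(1) is the one that Marshall and Shin \cite{MS} obtained for complex $L^2$-cohomology, at split primes, assuming the endoscopic classification. It is attained for Hermitian forms when $d=2$ \cite{Ma}; see \cite{DG} for further cases. Heuristically, Arthur parameters whose $\mathrm{SL}_2$ is principal in the dual of $L$ should contribute the exponent $\frac12\dim(\G/L)+\dim B_H$, where $B_H$ is a Borel subgroup of the centralizer $H$ of this $\mathrm{SL}_2$. This equals $e(\xi)$ when $\xi$ is semisimple and $W_L$ is the Weyl group of $H$. We use no classification of automorphic forms, and we do not claim that $e_i$ is always attained.
\end{remark}

\subsection{Overview of the proof}

The identities of geometric Sen theory hold integrally only up to a power of $p$, so they say nothing directly about $\bF_p$-cohomology. We work on the tilt instead. There we can compute modulo a power $u^N$ of a pseudo-uniformizer that is far larger than all the losses.

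As in the theory of wave front sets, we test the cohomology against characters of $K_m/K_{2m}$, for large $m$. Ours take values in valuation rings of characteristic $p$ modulo $u^N$. In the limit, such a character is a section $x$ of $\g^*\otimes\cO(1)$ on the Fargues--Fontaine curve. The Brian\c con--Skoda theorem produces a section $x$ that is seen by $\tilde H^i$ and depends on at least $\dim\tilde H^i$ parameters.

A point of the curve gives a value $\xi$ of $x$, and pairing $\xi$ with the geometric Sen operator gives a $1$-form. Its zero locus is the preimage of $\Fl^\xi$ under the Hodge--Tate period map. Away from this locus the character oscillates along small polydiscs, and we show that it then has almost no cohomology. If $\dim\Fl^\xi<d-i$, the locus can be avoided by a complete intersection of dimension $i$, and the weak Lefschetz theorem applies. Hence $x$ takes values in $S_i$. This step is a nonabelian analogue of the generic vanishing theorem of Green--Lazarsfeld \cite{GL}; compare also \cite{BSS}. Our use of infinitely many points of the curve is related to Sorgdrager's use of several radii of analyticity for $\mathrm{GL}_2$ \cite{So}.

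It remains to count the parameters of $x$. Its characteristic polynomial accounts for at most $\nu(\xi)$ of them. The Kirillov--Kostant form shows that at most $\frac12\dim(\G\cdot\xi)$ remain. This imitates the isotropy of Hitchin fibers (cf.\ \cite{Gi}), and uses an elementary relative of the Jacobian criterion of \cite[Sec.~IV.4]{FS}. Higgs bundles on the curve are also studied in \cite{Fo}.

Section \ref{sec-char} constructs $x$. Section \ref{sec-disc} contains the computation on polydiscs, which Section \ref{sec-Sh} applies to Shimura varieties. Section \ref{sec-FF} counts parameters, and Section \ref{sec-end} deduces the results above.

\subsection*{Notation and conventions}

We write $C$ for a completed algebraic closure of $\bQ_p$, and fix $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in C^\flat$. The Killing form identifies $\g$ with $\g^*$. Thus $z\in\Fl^\xi$ if and only if $\xi$ vanishes on the nilradical $\mathfrak n_z$. Almost mathematics is with respect to the topologically nilpotent elements.

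Replacing $K$ by some $K_j$ only shifts $m$. So we may assume that $K=\exp\g_0$ is small and that $[\g_0,\g_0]\subset p^2\g_0$. Then $p^{-j}\log$ identifies the group $K_j/K_{2j+1}$ with $\g_0/p^{j+1}$. We fix a basis $E_1,\dots,E_r$ of $\g_0$. Throughout,
\[
N=N(m)=p^{\lfloor\sqrt m\rfloor}.
\]

\section{Characters of deep congruence subgroups}\label{sec-char}

\subsection{The universal character}

Let $\Lambda_m=\bF_p[[K_m]]$ and $\Lambda=\Lambda_0$, with maximal ideal $\mathfrak m$. The ring $\gr_{\mathfrak m}\Lambda$ is a polynomial ring on the symbols of $b_j=\exp(E_j)-1$.

\begin{construction}\label{constr-chi}
Let $A=\bF_p[u,y_1,\dots,y_r]$. Define a character
\[
\chi_m:K_m\to(A/u^N)^\times,\qquad
\exp\Bigl(p^m\sum a_jE_j\Bigr)\mapsto\prod(1+uy_j)^{a_j}.
\]
We regard every $A/u^N$-module as a representation of $K_m$ through $\chi_m$.
\end{construction}

Let $\mathcal M$ be the compact space of multiplicative seminorms on $A$ that are bounded by $1$ and satisfy $|u|=\frac12$. It is the Berkovich unit polydisc over $\bF_p((u))$.

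\subsection{A point of the support}

\begin{proposition}\label{prop-point}
Let $P_\bullet$ be a complex of finite free $\Lambda$-modules with $M=H_i(P_\bullet)\neq0$. There is a point $\beta\in\mathcal M$ with the following properties.
\begin{enumerate}
\item The residues of $y_1(\beta),\dots,y_r(\beta)$ generate a field of transcendence degree at least $\dim M$ over $\bF_p$.
\item Let $h\in A$ and $a>0$. Suppose that, for all large $m$, an element of the form $u^{o(N)}h^{aN+o(N)}$ kills $H_i(A/u^N\otimes_{\Lambda_m}P_\bullet)$. Then $|h(\beta)|\leq|u|^{1/(a(r+1))}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Rees ring $\cR=\Lambda[v,\mathfrak m/v]\subset\Lambda[v^{\pm1}]$ is noetherian, and $\cR/v=\gr\Lambda$. Let $\cN$ be the image of $H_i(\cR\otimes_\Lambda P_\bullet)$ in $M[v^{\pm1}]$. Then $\cN/v=\gr M$ for a good filtration on $M$. Choose a prime $\mathfrak q$ of dimension $\dim M$ in its support.

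Let $q=p^m$, and put $u=v^q$ and $y_j=(b_j/v)^q$ in $\cR$. We have $[b_j^q,b_k^q]\in\mathfrak m^{q^2}$, so the $y_j$ commute modulo $u^N$ when $m$ is large. Left multiplication therefore makes $\cR/u^N$ a module over $A'/u^N$, where $A'=A[v]=\bF_p[v,y]$, and $K_m$ acts on it through $\chi_m$. Consider
\[
A'/u^N\otimes_{\Lambda_m}\Lambda\longrightarrow\cR/u^N.
\]
Both sides are free over $A'/u^N$, with respective bases $b^\alpha$ and $(b/v)^\alpha$ for $0\leq\alpha_j<q$. So $u^r$ kills the kernel and the cokernel. Also $A'$ is free over $A$. Consequently, if $z\in A$ kills $H_i(A/u^N\otimes_{\Lambda_m}P_\bullet)$, then $u^{2r}z$ kills $H_i(\cR/u^N\otimes_\Lambda P_\bullet)$, and hence its subquotient $\cN/u^N$.

If we identify both $\bF_p[y]$ and $\gr\Lambda$ with the polynomial ring in $r$ variables, the map between them is a power of Frobenius. So the preimage of $\mathfrak q$ does not depend on $m$; we again call it $\mathfrak q$. Let $I_m$ be the annihilator of the localization of $\cN/u^N$ in the regular local ring $A_{(u,\mathfrak q)}$. As $\cN$ has no $u$-torsion and $(\cN/u)_{(u,\mathfrak q)}\neq0$, we have $u^{N-1}\notin I_m$.

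The Brian\c con--Skoda theorem \cite{LS} says that $\overline{I^{s}}\subset I$ for every ideal $I$ of a regular local ring of dimension at most $s$. Hence $u^{n}$ is not integral over $I_m$, for $n=\lfloor(N-1)/(r+1)\rfloor$. So there is a discrete valuation $w_m$, nonnegative on $A_{(u,\mathfrak q)}$, with $w_m(I_m)>n\,w_m(u)$. Since $u^N\in I_m$, we have $w_m(u)>0$. After normalization, $w_m$ is a point $\beta_m\in\mathcal M$.

Let $\beta$ be an accumulation point of the $\beta_m$. Every element of $\bF_p[y]\smallsetminus\mathfrak q$ has absolute value $1$ at each $\beta_m$, hence at $\beta$. This proves (1). In the situation of (2), normalizing $w_m(u)=1$, we get $o(N)+(aN+o(N))w_m(h)>n$. This proves (2).
\end{proof}

\section{Non-stationary phase on polydiscs}\label{sec-disc}

In this section we fix an integer $w\geq1$, and view $u$ as an element of $C^\flat$ with $u^\sharp=p^{1/w}$. Let $F$ be a complete algebraically closed extension of $C^\flat$, with untilt $F^\sharp\supset C$. No constant below depends on $F$.

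\subsection{Preliminaries}\label{sec-prelim}

Fix $\varpi\in C^\flat$ with $|p|^{p/(p-1)}<|\varpi|<|p|^{1/(p-1)}$. Let $D_j$ be the polydisc $\{|t_1|,\dots,|t_d|\leq|p|^j|\varpi|\}$ over $F^\sharp$, pointed at the origin. For such a polydisc $D$, let $\tilde D$ be the limit of its pointed connected finite \'etale covers. It is a connected affinoid perfectoid space. We use the following standard facts; see \cite[Secs.~4--6]{S2}.

\begin{enumerate}
\item[(D1)] Every character $\pi_1(D)\to\bZ/p^j$ is the Kummer character of a unit $f$ with $f(0)=1$, because $\operatorname{Pic}D=0$.
\item[(D2)] The map $z\mapsto\log z^\sharp$ from $1+\cO^\flat(\tilde D)^{\circ\circ}$ to $\hat\cO(\tilde D)$ is surjective, with kernel $\epsilon^{\bQ_p}$.
\item[(D3)] Adjoining all $p$-power roots of the $\exp(t_j)$ gives an affinoid perfectoid $\bZ_p^d$-cover of $D_0$. Its tilt has ring of integers $\cO_F\langle s_1^{1/p^\infty},\dots,s_d^{1/p^\infty}\rangle$. The $j$-th generator $\tau_j$ of the Galois group multiplies $z_j=1+\varpi s_j$ by $\epsilon$.
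\item[(D4)] There is a constant $c$ such that every $f\in\hat\cO(\tilde D)$ lies within $c\sup_{\sigma\in\pi_1(D)}|\sigma f-f|$ of $\cO(D)$.
\end{enumerate}
The last fact follows from almost purity and Tate's normalized traces for the cover in (D3), which are defined over $C$. We denote the character of that cover by $\gamma=(\gamma_j):\pi_1(D_0)\to\bZ_p^d$.

\begin{lemma}\label{lem-split}
Let $\rho:\pi_1(D_{j_0})\to K$ be continuous, and $l=j_0+2\lceil\log_2m\rceil+2$. Then $\rho(\pi_1(D_{n+l}))\subset K_n$ for all $n\leq m$.
\end{lemma}

\begin{proof}
A unit $f$ with $f(0)=1$ is congruent to $1$ modulo $p^{j+2}$ once the radius is multiplied by $|p|^{j+2}$. It is then a $p^j$-th power. Suppose that the monodromy lies in $K_a$, and let $a<a'\leq2a+1$. The group $K_a/K_{a'}$ is abelian and killed by $p^{a'-a}$. By (D1), the monodromy lies in $K_{a'}$ once the radius is multiplied by $|p|^{a'-a+2}$. At most $\log_2m+1$ such steps are needed.
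\end{proof}

\begin{lemma}\label{lem-toric}
There is a constant $c_0$ with the following property. Let $\lambda_1,\dots,\lambda_d\in1+\mathfrak m_F$, and suppose that $|\lambda_1\epsilon^\alpha-1|\geq|u|^n$ for all $\alpha\in\bQ_p$, where $n\geq1$. Then $u^{c_0n}$ kills the cohomology of $D_0$ with coefficients in the twist of $\Of/u^N$ by $\prod\lambda_j^{\gamma_j}$.
\end{lemma}

\begin{proof}
Let $R$ be the ring in (D3). The cohomology is almost computed by the Koszul complex of the commuting operators $\lambda_j\tau_j-1$ on $R/u^N$. So it is enough to invert $\lambda_1\tau_1-1$ on $R[1/u]$, with an inverse of norm $|u|^{-O(n)}$.

We have $|\tau_1s_1-s_1|\leq\delta:=|\epsilon-1|/|\varpi|<1$. Let $q$ be the least power of $p$ with $\delta^q<|u|^n$; then $q=O(n)$. Let $R'\subset R$ be the closed $\cO_F$-subalgebra generated by $s_1^q$ and all $s_j^{1/p^\infty}$ with $j\geq2$. On $R'$ we have $|\tau_1-1|\leq\delta^q$.

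Let $\alpha$ range over $\bZ[1/p]\cap[0,q)$. The $s_1^\alpha$ form a topological basis of $R$ over $R'$. The $z_1^\alpha$ and the $(\varpi s_1)^\alpha$ have the same $\bF_p$-span. Hence
\[
\varpi^qR\subset\widehat{\bigoplus}_\alpha z_1^\alpha R'\subset R.
\]
On $z_1^\alpha R'$, our operator is the scalar $\lambda_1\epsilon^\alpha-1$ plus an operator of smaller norm. Its inverse on $R[1/u]$ therefore exists and has norm at most $|u|^{-n}|\varpi|^{-q}$.
\end{proof}

\subsection{One character}

\begin{definition}\label{def-Sen}
A \emph{Sen datum} on $D_{j_0}$, bounded by $b$, consists of a continuous homomorphism $\rho:\pi_1(D_{j_0})\to K$, commuting nilpotent elements $\theta_1,\dots,\theta_d$ of $\End(\g)\otimes\cO(D_{j_0})$, and an invertible $B\in\End(\g)\otimes\hat\cO(\tilde D_{j_0})$. We require that $B$, $B^{-1}$ and the $\theta_j$ have norm at most $b$, that
\begin{equation}\label{eq-Sen}
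\sigma(B)=\Ad(\rho(\sigma))^{-1}\,B\,\exp\Bigl(\sum\gamma_j(\sigma)\theta_j\Bigr),
\end{equation}
and that the value of $B\theta_jB^{-1}$ at the base point be $\ad\Theta_j$, for some $\Theta_j\in\g\otimes F^\sharp$.
\end{definition}

For $y\in\cO_F^r$, define $\xi(y)\in\g^*\otimes F^\sharp$ by
\begin{equation}\label{eq-xi}
\langle\xi(y),E_j\rangle=\log(1+uy_j)^\sharp.
\end{equation}
Its norm is bounded in terms of $w$. Given a Sen datum, put $D=D_{m+l}$, with $l$ as in Lemma \ref{lem-split}. Every $A/u^N$-module gives a local system on $D$, through $\chi_m\circ\rho$.

\begin{proposition}\label{prop-phase}
Fix $j_0$, $b$ and $\eta>0$. There is an integer $c$ such that the following holds for all large $m$, uniformly in the Sen datum. Let $y\in\cO_F^r$ satisfy
\begin{equation}\label{eq-nonstat}
\max_j|\langle\xi(y),\Theta_j\rangle|\geq\eta,
\end{equation}
and let $\chi$ be the specialization of $\chi_m\circ\rho$ at $y$. Then $u^{m^c}$ kills $H^*(D,\chi\otimes\Of/u^N)$.
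\end{proposition}

\begin{proof}
Let $m'=\lfloor m/2\rfloor$ and $D'=D_{m'+l}$. By Lemma \ref{lem-split} and \eqref{eq-Sen}, we have $\sigma B-B=O(p^{m'})$ for $\sigma\in\pi_1(D')$. By (D4), $B$ is within $O(p^{m'})$ of a bounded analytic function on $D'$. On $D$, such a function is constant up to $O(p^{m-m'})$. Thus, on $\tilde D$,
\[
B=B(0)+O(p^{m'}),\qquad\theta_j=\theta_j(0)+O(p^{m'}).
\]
For $\sigma\in\pi_1(D)$, write $\rho(\sigma)=\exp(p^mY_\sigma)$ and $\gamma_j(\sigma)=p^{m+l}\gamma'_j(\sigma)$. Rescaling identifies $(D,\gamma')$ with $(D_0,\gamma)$. View $\xi=\xi(y)$ as a linear form on $\End(\g)$, by means of a fixed left inverse of $\ad$, and put $f=p^{-m}\langle\xi,B\,B(0)^{-1}\rangle$. Expanding \eqref{eq-Sen} gives
\begin{equation}\label{eq-first}
\sigma f-f=-\langle\xi,Y_\sigma\rangle+\sum_j\gamma'_j(\sigma)\,p^l\langle\xi,\Theta_j\rangle+O(p^{m'}).
\end{equation}

We lift this identity to the tilt using (D2). Choose $\Phi$ with $\log\Phi^\sharp=f$, and $\lambda_j\in1+\mathfrak m_F$ with $\log\lambda_j^\sharp=p^l\langle\xi,\Theta_j\rangle$. An element of $p^2\hat\cO^+(\tilde D)$ has a lift congruent to $1$ modulo $u$. So the error term has a lift congruent to $1$ modulo $u^{p^{m'-O(1)}}$, and in particular modulo $u^N$. Therefore
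\[
\frac{\sigma\Phi}{\Phi}\equiv\chi(\sigma)^{-1}\,\epsilon^{a(\sigma)}\prod_j\lambda_j^{\gamma_j'(\sigma)}\pmod{u^N}
\]
for some $a(\sigma)\in\bQ_p$. It follows that $\sigma\mapsto\epsilon^{a(\sigma)}\bmod u^N$ is a continuous character, of $p$-power order. By (D1), it equals $\sigma\Psi/\Psi$, where $\Psi$ is a $p$-power root of the tilt of a unit of absolute value $1$. Both $\Phi$ and $\Psi$ are units of $\Of(\tilde D)$. Hence $\chi\otimes\Of/u^N$ is isomorphic to the twist of $\Of/u^N$ by $\prod\lambda_j^{\gamma'_j}$.

Suppose that the maximum in \eqref{eq-nonstat} occurs at $j=1$. If $z\in F$ and $|z-1|\leq|p|^{p^n}$, then $|\log z^\sharp|\leq|p|^n$. Since $|\log(\lambda_1\epsilon^\alpha)^\sharp|\geq|p|^l\eta$, we get $|\lambda_1\epsilon^\alpha-1|\geq|u|^{O(p^l)}$ for all $\alpha\in\bQ_p$. Now $p^l$ is bounded by a power of $m$, and Lemma \ref{lem-toric} applies.
\end{proof}

\subsection{Families of characters}

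\begin{corollary}\label{cor-family}
Keep the constants of Proposition \ref{prop-phase}. Let $h\in A$ and $a>0$. Suppose that \eqref{eq-nonstat} holds at every point $y$ of the unit polydisc, over any complete extension of $F$, at which $|h(y)|>|u|^a$. Put
\[
z_m=u^{m^c+1}h^{\lceil N/a\rceil}.
\]
Then $z_m^{(d+1)(r+1)}$ kills $H^*(D,Q\otimes_{\bF_p[u]}\Of)$ for every $A/u^N$-module $Q$.
\end{corollary}

\begin{proof}
We work in almost modules, and put $z=z_m/u$. Let $R=\cO_F\langle y^{1/p^\infty}\rangle$. As $Q\otimes_{\bF_p[u]}\cO_F$ is a direct summand of $Q\otimes_AR$, it suffices to treat $Q'\otimes_{\cO_F}\Of$ for an $R/u^N$-module $Q'$. By almost purity for the cover in (D3), its cohomology is that of $\mathcal G\otimes_RQ'$. Here $\mathcal G$ is a Koszul complex of almost flat $R/u^N$-modules in degrees $[0,d]$, independent of $Q'$.

Let $Y=\operatorname{Spa}(R[1/u],R)$. Take a point of $Y$, and let $F'$ be a completed algebraic closure of its residue field. The complex $\mathcal G\otimes_R\cO_{F'}$ computes the cohomology of the corresponding character on $D_{F'}$. This cohomology is killed by $z$: by Proposition \ref{prop-phase} if $|h|>|u|^a$ in $F'$, and because $u^N$ divides $z$ otherwise. By faithful flatness, the same holds for the stalk of $\mathcal G\otimes_R\cO_Y^+$. So $z^{d+1}$ is zero on this stalk in the derived category. It therefore kills the cohomology sheaves of
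\[
(\mathcal G\otimes_RQ')\otimes^{\mathrm L}_{R/u^N}\cO_Y^+/u^N.
\]
The spectral space $Y$ has dimension $r$, hence cohomological dimension at most $r$. Moreover $R\Gamma(Y,\cO_Y^+/u^N)=R/u^N$ almost \cite[Thm.~6.3]{S1}. By the projection formula, the hypercohomology of the displayed complex is the cohomology of $\mathcal G\otimes_RQ'$. It is thus almost killed by $z^{(d+1)(r+1)}$.
\end{proof}

\section{The support of completed cohomology}\label{sec-Sh}

\subsection{Hodge--Tate periods and Sen operators}

Choose an isomorphism $\iota:\bC\to C$, and view all varieties over $C$. Since $K$ is small, $X_0$ is finite \'etale over a component of a Shimura variety of neat level.

Let $\bar X$ be a smooth projective toroidal compactification of some $X_{m_0}$, with strict normal crossings boundary, that maps to a toroidal compactification of the Shimura variety. Its log canonical bundle $\omega$ is the pullback of an ample bundle on the minimal compactification \cite[Sec.~3.3]{LP}. The normalizations $\bar X_m$ of $\bar X$ in $X_m$ form a pro-Kummer \'etale $K_{m_0}$-torsor $\bar X_\infty$. We need the following two facts. They are known for Shimura varieties, and pass to $\bar X$ by log \'etale pullback.

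\begin{enumerate}
\item[(H1)] There is a period map $\pi_\HT:\bar X_\infty\to\Fl$. The very ample bundle $\mathcal L=\det T_\Fl$ pulls back to $\omega\otimes\hat\cO$. See \cite[Thm.~4.2.3]{LP} and \cite[Thm.~4.2.1]{RC}.
\item[(H2)] The space $\bar X$ is covered by affinoids $U$ with toric charts $T_1,\dots,T_d$ and the following property. Let $\tilde U$ be obtained from the preimage of $U$ in $\bar X_\infty$ by adjoining all $p$-power roots of the $T_j$. There are commuting nilpotent $\theta_j\in\End(\g)\otimes\cO(U)$ and an invertible $B\in\End(\g)\otimes\hat\cO(\tilde U)$ satisfying \eqref{eq-Sen} for the Galois group $K_{m_0}\times\bZ_p^d$. Moreover $B\theta_jB^{-1}=\ad\Theta_j$, where $\Theta_1,\dots,\Theta_d$ is a basis of the pullback of the bundle $z\mapsto\mathfrak n_z$.
\end{enumerate}
In (H2), $B$ is the Hodge--Tate comparison isomorphism of the adjoint local system over the toric cover, and $\theta$ is, up to sign, its Higgs field \cite[Sec.~3.2]{DLLZ2}. The last assertion is Rodr\'iguez Camargo's computation of the geometric Sen operator \cite[Sec.~5]{RC}. See also the proofs of \cite[Thms.~4.2.3 and 4.3.1]{LP}.

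\subsection{Algebraic approximation}

Fix a basis $\sigma_0,\sigma_1,\dots$ of $H^0(\Fl,\mathcal L)$. For a section $s$, put $\|s\|=|s|/\max|\sigma_j|$. The next lemma provides, for all Shimura varieties, sections that play the role of the fake Hasse invariants of \cite{S3}.

\begin{lemma}\label{lem-approx}
Let $s_1,\dots,s_k\in H^0(\Fl,\mathcal L)$ and $n\geq0$. For $m$ large, the set where all $\|\pi_\HT^*s_a\|\leq|p|^n$ is the preimage of a quasi-compact open $W\subset\bar X_m$. For $m$ large and $q$ sufficiently divisible, there is a nonempty $p$-adically open set of tuples $(t_1,\dots,t_k)$ in $H^0(\bar X_m,\omega^q)^k$ whose common zeros lie in $W$.
\end{lemma}

\begin{proof}
The first assertion holds for any quasi-compact open subset of the limit. Let $\mathcal L'\subset\omega\otimes\hat\cO$ be the invertible $\hat\cO^+$-module generated by the pullbacks of the $s_a$ and the $p^n\sigma_j$.

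By the Ax--Sen--Tate theorem, the value of a section of $\hat\cO$ at a point of $\bar X_\infty$ lies in the completion of the union of the residue fields at finite level. So each of our generators is locally congruent, modulo $p\mathcal L'$, to a section of finite level. By quasi-compactness, finitely many open subsets of one $\bar X_m$ suffice. We may assume that these subsets and sections are defined over a finite extension of $\bQ_p$.

The approximating sections generate an invertible $\cO^+$-lattice in $\omega$, and their classes modulo $p$ glue. By Raynaud's theory and formal GAGA, the lattice comes from a line bundle $\mathfrak L$ on a normal projective model $\mathfrak X$ of $\bar X_m$. The glued classes generate $\mathfrak L/p$. So $\mathfrak L$ is semiample on the special fiber, and $\omega$ is semiample on the generic fiber. A theorem of Witaszek \cite[Thm.~1.1]{Wi} says that these two conditions imply that $\mathfrak L$ is semiample.

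Let $g:\mathfrak X\to\mathfrak Y$ be the associated contraction. A power of $\mathfrak L$ is the pullback of an ample bundle on $\mathfrak Y$. The fibers of $g$ are geometrically connected, so $\cO_{\mathfrak Y}/p\to g_*(\cO_{\mathfrak X}/p)$ induces an isomorphism on perfections. Hence a power of the class of $s_a$ descends to $\mathfrak Y/p$. By Serre vanishing, a higher power lifts to $\mathfrak Y$.

We obtain global sections with $t_a\equiv\pi_\HT^*s_a^q$ modulo $p(\mathcal L')^q$, and this is an open condition on $t_a$. Outside the preimage of $W$, some $s_a$ generates $\mathcal L'$, and so $t_a$ does not vanish.
\end{proof}

\subsection{The support theorem}

Fix $i<d$ with $\tilde H^i\neq0$, and put $k=d-i$. A finite cell structure on the Borel--Serre compactification gives a finite free complex $P_\bullet$ of $\Lambda$-modules whose homology is dual to $\tilde H^*$. Let $\beta\in\mathcal M$ be the point given by Proposition \ref{prop-point}. It depends neither on $\iota$ nor on the integer $w$ of Section \ref{sec-disc}.

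Let $F$ be a completed algebraic closure of the residue field of $\beta$. For each $w\geq1$, the equation $u^\sharp=p^{1/w}$ determines an untilt of $F$. Formula \eqref{eq-xi} then gives a point $\xi_w(\beta)$ of $\g^*$ over this untilt.

\begin{proposition}\label{prop-support}
Let $s_1,\dots,s_k\in H^0(\Fl,\mathcal L)$. Let $f$ be a polynomial on $\g^*$, with coefficients in $\bQ_p$, that vanishes at every $\xi$ for which the $s_a$ have a common zero on $\Fl^\xi$. Then $f(\xi_w(\beta))=0$ for all $w\geq1$.
\end{proposition}

\begin{proof}
The function $\phi(y)=f(\xi(y))$ belongs to the untilt of $\bF_p((u^{1/p^\infty}))\langle y^{1/p^\infty}\rangle$. Scale $f$ so that $|\phi|\leq1$. Fix an integer $a\geq1$. By the approximation lemma \cite[Cor.~6.7]{S1}, there are $h\in A$ and a power $q$ of $p$ such that
\begin{equation}\label{eq-approx}
\max(|h|^{1/q},|u|^a)=\max(|\phi|,|u|^a)
\end{equation}
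at every point. We shall show that a suitable multiple of a power of $h$ kills the cohomology.

The Berkovich space of pairs $(z,\xi)$, with $z\in\Fl$, $\xi$ in a fixed ball and $|f(\xi)|\geq|u|^a$, is compact. On it, the functions $\|s_1(z)\|,\dots,\|s_k(z)\|$ and the norm of $\xi|_{\mathfrak n_z}$ have no common zero. So there is an $n$ such that this norm is at least $|p|^n$ whenever all $\|s_j(z)\|\leq|p|^n$.

Apply Lemma \ref{lem-approx} with this $n$. Rename the resulting level $m_0$, and pull everything back to a smooth refinement $\bar X$ of its compactification. Let $\bar Z\subset W$ be the zero locus of a general tuple $(t_1,\dots,t_k)$ in the open set of the lemma, and put $Z=\bar Z\cap X_{m_0}$. By Bertini's theorem, $\bar Z$ is smooth and transverse to the boundary. By the Lefschetz theorem for general linear sections of smooth quasi-projective varieties \cite[Part~II, 1.2]{GM}, the map $H^i(X_{m_0},\bL)\to H^i(Z,\bL)$ is injective for every local system $\bL$.

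Let $m$ be large and $Q$ an $A/u^N$-module. Let $\bL$ be the direct image on $X_{m_0}$ of the local system $Q$ on $X_m$. Write $\mathcal F=\bL\otimes_{\bF_p[u]}\Of$. This is a Kummer \'etale sheaf on $\bar X$, since a power of Frobenius identifies $\Of/u^N$ with a quotient of $\cO^+/p$. Consider
\begin{equation}\label{eq-factor}
H^i(X_m,Q)\otimes_{\bF_p[u]}\cO_{C^\flat}\longrightarrow H^i(W_\ket,\mathcal F)\longrightarrow H^i(\bar Z_\ket,\mathcal F).
\end{equation}
The last group is almost isomorphic to $H^i(Z,\bL)\otimes_{\bF_p[u]}\cO_{C^\flat}$. This is the primitive comparison theorem \cite[Thm.~6.2.1]{DLLZ1}, applied to a finite Galois cover trivializing $\bL$ and combined with Hochschild--Serre. So the composite \eqref{eq-factor} is almost injective.

We now bound the middle term. Let $U\subset W$ be an affinoid as in (H2). For $j_0$ large, the vector fields $T_j\partial/\partial T_j$ integrate to a map of log adic spaces
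\[
\mu:U\times D_{j_0}\to U,\qquad\mu^*T_j=\exp(t_j)\,T_j.
\]
Let $D=D_{m+l}$. Since $\mu$ is the identity on $U\times\{0\}$, the cohomology of $\mathcal F$ on $U$ is a retract of the cohomology of $\mu^*\mathcal F$ on $U\times D$. We compute the latter by projecting to the first factor.

The neighborhoods of a log geometric point of $U$ extract all roots of the boundary coordinates \cite[Sec.~4.4]{DLLZ1}. So the stalks of the higher direct images of $\mu^*\mathcal F$ are its \'etale cohomology groups on the polydisc $D$ over such points. Up to almost isomorphism, points of rank one suffice. Lift such a point to $\tilde U$, and pull back (H2) along its $\mu$-orbit. The toric cover pulls back to the cover given by the roots of the $\exp(t_j)$. We therefore get a Sen datum, with a bound $b$ depending only on $U$.

By Lemma \ref{lem-split}, the monodromy on $D$ lies in $K_m$. So $\mu^*\bL$ restricts on $D$ to a direct sum of local systems $Q$, each attached to one of the lifts. If $|h(y)|>|u|^{aq}$, then $|\phi(y)|>|u|^a$ by \eqref{eq-approx}. By the choice of $n$, and because the $\Theta_j$ are a basis of $\mathfrak n_z$ over the quasi-compact $\tilde U$, condition \eqref{eq-nonstat} then holds with an $\eta>0$ depending only on $U$ and $n$. Corollary \ref{cor-family} shows that the higher direct images are killed by $z_m^{(d+1)(r+1)+1}$, where
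\[
z_m=u^{m^c+1}h^{\lceil N/(aq)\rceil}.
\]

Cover $W$ by finitely many such $U$, and apply this to them and to their intersections. In each total degree at most $i$, the Leray and \v Cech spectral sequences have at most $i+1$ terms. By \eqref{eq-factor} and faithful flatness, $z_m^\kappa$ kills $H^i(X_m,Q)$, where \emph{$\kappa$ depends only on $d$ and $r$}. Taking for $Q$ the $\bF_p$-linear dual of $A/u^N$, we find that $z_m^\kappa$ kills $H_i(A/u^N\otimes_{\Lambda_m}P_\bullet)$.

Since $m^c=o(N)$, Proposition \ref{prop-point}(2) gives $|h(\beta)|\leq|u|^{aq/(\kappa(r+1))}$. By \eqref{eq-approx}, we get $|\phi(\beta)|\leq|u|^{a/(\kappa(r+1))}$. Letting $a$ tend to infinity finishes the proof.
\end{proof}

Let $\cX_F$ be the schematic Fargues--Fontaine curve of $F$ over $\bQ_p$. The map $z\mapsto\log[z]$ identifies $1+\mathfrak m_F$ with $H^0(\cX_F,\cO(1))$. Evaluation at an untilt is $z\mapsto\log z^\sharp$ \cite{FF}. Define
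\[
x\in H^0(\cX_F,\g^*\otimes\cO(1)),\qquad\langle x,E_j\rangle=\log[1+uy_j(\beta)].
\]
From now on, a \emph{subfield} of $F$ means a complete algebraically closed subfield containing $u$. We write $\td F'$ for the transcendence degree over $\bF_p$ of the residue field of a subfield $F'$.

\begin{theorem}\label{thm-support}
The section $x$ takes values in the cone $S_i$. If it is defined over a subfield $F'$, then $\dim\tilde H^i\leq\td F'$.
\end{theorem}

\begin{proof}
Such a subfield contains the $y_j(\beta)$, so the second claim follows from Proposition \ref{prop-point}(1).

Let $V\subset\g^*_{\bQ_p}$ be the smallest closed cone in which $x$ takes values. It is geometrically irreducible, because $\cX_F$ is. Given $s_1,\dots,s_k$ defined over $\overline{\bQ}_p$, let $Y_s$ be the closed cone of those $\xi$ for which they have a common zero on $\Fl^\xi$. Let $f$ be homogeneous, defined over $\bQ_p$, and zero on $Y_s$.

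The untilts attached to the integers $w$ prime to $p$ are distinct points of $\cX_F$. By Proposition \ref{prop-support}, $f(x)$ has infinitely many zeros, so $f(x)=0$. Thus $V$ lies in the finite union of the Galois conjugates of $Y_s$. Being irreducible and Galois stable, it lies in $Y_s$.

So, for $\xi\in V(\overline{\bQ}_p)$, the variety $\Fl^\xi$ meets every intersection of $k$ hyperplanes, and $\dim\Fl^\xi\geq k$. This holds for every $\iota$, whence $V\subset S_i$.
\end{proof}

\section{Higgs fields on the Fargues--Fontaine curve}\label{sec-FF}

In this section $F$ is any complete algebraically closed extension of $\bF_p((u))$. We use the classification of vector bundles on $\cX_F$ and the basic facts on their cohomology \cite{FF}, \cite[Ch.~II]{FS}. We give $H^0(\cX_F,\cO(n))$ the supremum norm on a fixed annulus containing a fundamental domain for Frobenius. These norms are submultiplicative.

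\subsection{A tangent space bound}

Let $\cE=\bigoplus\cO(n_j)$ be a finite sum of line bundles, $s\in H^0(\cX_F,\cE)$, and $F_1$ a subfield of $F$.

\begin{lemma}\label{lem-rigid}
Suppose that $s$ is not defined over $F_1$. Then there is a complete algebraically closed $\Omega\supset F$ such that the numbers $\|\sigma s-s\|$, for isometric $F_1$-embeddings $\sigma:F\to\Omega$, fill an interval $[0,\delta]$ with $\delta>0$.
\end{lemma}

\begin{proof}
As $F_1$ is algebraically closed, the norm on $F\hat\otimes_{F_1}F$ is multiplicative \cite[Sec.~3]{Po}. So this ring has no nontrivial idempotent, and its Berkovich spectrum is connected. The norm of the difference of the two pullbacks of $s$ is a continuous function on the spectrum, and vanishes at the diagonal point. It is not identically zero, since sections of $\cE$ satisfy v-descent \cite[Prop.~II.2.1]{FS}. Take $\Omega$ large enough to contain all the completed residue fields, compatibly with the first factor $F$.
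\end{proof}

For a vector bundle $T$, let $T^{>0}$ be its part of positive slope, and put $\deg^+T=\deg T^{>0}$. This is the largest degree of a subsheaf of $T$, and every subsheaf of that degree contains $T^{>0}$. The function $\deg^+$ is subadditive in extensions.

\begin{proposition}\label{prop-tangent}
Let $\cY$ be a closed subscheme of the total space of $\cE$ over $\cX_{F_1}$, through which $s$ factors. Let $T\subset\cE$ be the kernel of the relative differentials at $s$ of the equations of $\cY$. Then $s$ is defined over a subfield $F_2\supset F_1$ with $\td F_2\leq\td F_1+\deg^+T$.
\end{proposition}

\begin{proof}
Suppose $T^{>0}\neq0$. Choose a closed point of $\cX_{F_1}$ and a coordinate of $\cE$ that is nonzero on the fiber of $T^{>0}$ there. Requiring this coordinate to vanish at that point lowers $\deg^+$. Repeat this at distinct points. After at most $\deg^+T$ steps, we obtain $\cE'\subset\cE$ such that $T'=T\cap\cE'$ has slopes $\leq0$.

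The value of each chosen coordinate of $s$, at the chosen point, lies in an untilt of $F$. Adjoin it to the corresponding untilt of the current subfield, take the completed algebraic closure, and tilt back. This raises $\td$ by at most one. Let $F_2$ be the field obtained from $F_1$ after all steps. We show that $s$ is defined over $F_2$.

Write $\cY$ as the zero scheme of a polynomial map $P:\cE\to\mathcal F$ over $\cX_{F_1}$, where $\mathcal F$ is a sum of line bundles. Fix a complete algebraically closed $\Omega\supset F$, and take sections on $\cX_\Omega$. The kernel $V_0=H^0(T')$ of
\[
dP_s:H^0(\cE')\to H^0(\mathcal F)
\]
is finite-dimensional over $\bQ_p$. We claim that the image is closed. As $T'$ has slopes $\leq0$, it embeds in some $\cO^n$. Let $\cE''$ be the pushout of $\cE'$ along this embedding. Our map factors as
\[
H^0(\cE')\hookrightarrow H^0(\cE'')\twoheadrightarrow H^0(\cE'/T')\hookrightarrow H^0(\mathcal F).
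\]
The middle map is onto with kernel $\bQ_p^n$, because $H^1(\cO)=0$. The outer maps are closed embeddings, because the ring of functions on the annulus is a noetherian Banach algebra. This proves the claim.

Let $\sigma:F\to\Omega$ be an isometric $F_2$-embedding, and $v=\sigma s-s$. Then $v\in H^0(\cE')$ and $P(s+v)=0$. So $dP_s(v)=O(\|v\|^2)$ for small $v$. By the open mapping theorem, the distance from $v$ to $V_0$ is $O(\|v\|^2)$. If $v$ is small, $\|v\|$ is therefore the norm of an element of $V_0$. There are only countably many such norms, and we conclude by Lemma \ref{lem-rigid}.
\end{proof}

\begin{corollary}\label{cor-tangent}
Let $\cY$ be projective over the total space of $\cE$ over $\cX_{F_1}$. Suppose that $s$ lifts to a map $\tilde s$ from $\cX_F$ to the smooth locus of $\cY\to\cX_{F_1}$. Then the same conclusion holds with $T=\tilde s^*T_{\cY/\cX_{F_1}}$.
\end{corollary}

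\begin{proof}
Every line bundle on $\cX_F$ is some $\cO(n)$. So $\tilde s$ is given by $s$ and by sections of $\cO(n)$ without common zero. Apply Proposition \ref{prop-tangent} to the affine cone over $\cY$. Its tangent bundle along this section is an extension of $T$ by $\cO$.
\end{proof}

\subsection{The number of parameters of a Higgs field}

\begin{theorem}\label{thm-Higgs}
Let $x\in H^0(\cX_F,\g\otimes\cO(1))$, and let $\xi$ be its value at a geometric generic point. Then $x$ is defined over a subfield $F'$ with $\td F'\leq e(\xi)$.
\end{theorem}

\begin{proof}
Let $a$ be the image of $x$ in $\mathfrak c=\g/\!/\G$. Its coordinates are sections of line bundles. Let $L$, $\z$ and $W_L$ be attached to $\xi$.

\emph{Step 1: the point $a$.} The variety $\z/W_L$ is the normalization of the image of $\z$ in $\mathfrak c$. It maps isomorphically over the stratum of semisimple classes with centralizer conjugate to $L$. This stratum contains the generic point of $a$. As $\cX_F$ is geometrically irreducible, the stratum is defined over $\bQ_p$, and so is the graded variety $\z/W_L$.

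Being a system of parameters is an open condition. So there is a homogeneous system of parameters $f_j$ over $\bQ_p$ whose degrees $d_j$ sum to $\nu(\xi)$. The $f_j(a)$ are rational sections of $\cO(d_j)$ that are integral, hence regular. By Proposition \ref{prop-tangent}, applied to the whole of $\bigoplus\cO(d_j)$, they are defined over a subfield $F_1$ with $\td F_1\leq\nu(\xi)$. The coordinates of $a$ are integral over the $f_j(a)$, so they have finitely many conjugates over $F_1$. By Lemma \ref{lem-rigid}, $a$ is defined over $F_1$.

\emph{Step 2: a model of the orbit.} The fiber of $\g\to\mathfrak c$ over the generic point of $a$ has finitely many geometric orbits. Let $O$ be the union of the Galois conjugates of the one containing $\xi$. It is a smooth variety over the function field of $\cX_{F_1}$, of dimension $2n=\dim(\G\cdot\xi)$.

Let $\cY$ be the functorial resolution \cite{Te} of the closure of $O$ in the total space of $\g\otimes\cO(1)$. It is regular and projective over that closure, it contains $O$, and $\G$ acts on it. The section $x$ lifts to $\tilde x:\cX_F\to\cY$.

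This lift lands in the smooth locus $\cY^{\mathrm{sm}}$ of $\cY\to\cX_{F_1}$. Over the generic point this is clear. A uniformizer at a closed point of $\cX_{F_1}$ remains one on $\cX_F$, so it is a regular parameter of $\cY$ at the image of $\tilde x$. The fiber is then regular there, hence smooth, as all residue fields have characteristic zero.

Let $T=\tilde x^*T_{\cY/\cX_{F_1}}$. The action map $\g\otimes\cO\to T$ is generically surjective. So $T$ has slopes $\geq0$, and $\deg^+T=\deg T$. The Kirillov--Kostant form is a nondegenerate $\cO(1)$-valued $2$-form on $O$. Step 3 shows that it extends to a relative form on $\cY^{\mathrm{sm}}$. Its $n$-th power is then a nonzero map $\det T\to\cO(n)$. Hence $\deg T\leq n$, and Corollary \ref{cor-tangent} gives the theorem.

\emph{Step 3: regularity of the form.} We adapt the argument used in \cite{Pa} for nilpotent orbits. We may localize on $\cX_{F_1}$ to trivialize $\cO(1)$, and pass to a finite normal cover $\cX'$, which is faithfully flat. So we may assume that $\G$ and $L$ are split, that $a$ lifts to $z\in\z(\cX')$, and, taking one component at a time, that $O=\G\cdot(z+\zeta)$ for a constant nilpotent $\zeta\in\mathfrak l=\operatorname{Lie}L$.

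Let $\mathfrak u$ be the nilradical of a parabolic with Levi subgroup $L$, and grade $\mathfrak l$ by an $\mathfrak{sl}_2$-triple for $\zeta$. Let $R$ be the parabolic subgroup with Lie algebra $\mathfrak r=\mathfrak l_{\geq0}+\mathfrak u$, and put $\mathfrak v=\mathfrak l_{\geq2}+\mathfrak u$. The scheme
\[
\cY'=\G\times^R(z+\mathfrak v)
\]
is smooth over $\cX'$ and proper over $\g\times\cX'$. Over the generic point, $R\cdot(z+\zeta)$ is open in $z+\mathfrak v$, and the stabilizer of $z+\zeta$ in $\G$ lies in $R$. So $O$ is open and dense in the generic fiber of $\cY'$.

Let $x_0$ lie in this open $R$-orbit. A tangent vector at $(1,x_0)$ is a pair $(Y,v)\in\g\oplus\mathfrak v$, and $v=[Y_1,x_0]$ for some $Y_1\in\mathfrak r$. We have $\langle x_0,[\mathfrak r,\mathfrak r]\rangle=0$. So the value of the form on two such vectors is
\[
\langle x_0,[Y+Y_1,Y'+Y_1']\rangle=\langle x_0,[Y,Y']\rangle+\langle Y,v'\rangle-\langle Y',v\rangle.
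\]
The right side is regular everywhere, so the form extends to $\cY'$. By properness, the birational map $\cY^{\mathrm{sm}}_{\cX'}\dashrightarrow\cY'$ is defined in codimension one. The form is therefore regular on the regular scheme $\cY^{\mathrm{sm}}_{\cX'}$.
\end{proof}

\begin{proposition}\label{prop-sym}
Let $V$ be a symplectic space of dimension $2g$ over $\bQ_p$. A section $x$ of $\mathfrak{sp}(V)\otimes\cO(1)$ of generic rank $n<2g$ is defined over a subfield $F'$ with $\td F'\leq gn$.
\end{proposition}

\begin{proof}
Identify $\mathfrak{sp}(V)$ with $\Sym^2V$. Let $\cY$ classify an $n$-plane $H\subset V$ together with an element of $\Sym^2H\otimes\cO(1)$. It is smooth over the curve, and $x$ lifts to it. Let $-a\leq0$ be the degree of the resulting subbundle $H\subset V\otimes\cO$. The discriminant of $x$ is a nonzero section of $\cO(n-2a)$, so $2a\leq n$.

The tangent bundle $T$ is generically generated by $\mathfrak{gl}(V)$, so its slopes are $\geq0$. It is an extension of $\mathcal{H}om(H,V/H)$ by $\Sym^2H\otimes\cO(1)$. Thus
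\[
\deg^+T=(2g-n-1)a+\tfrac12n(n+1)\leq gn,
\]
and Corollary \ref{cor-tangent} applies.
\end{proof}

\section{Bounds for completed cohomology}\label{sec-end}

\subsection{Proof of Theorem \ref{thm-main}}

\begin{lemma}\label{lem-Betti}
If $\dim\tilde H^j\leq e$ for all $j\leq i$, then $\dim_{\bF_p}H^i(X_m,\bF_p)=O(p^{me})$.
\end{lemma}

\begin{proof}
By Hochschild--Serre, it suffices to bound $\operatorname{Tor}_*^{\Lambda_m}(\bF_p,M)$ when $M$ is the dual of $\tilde H^j$ and $j\leq i$. Pass to associated graded modules. The dimension is then at most that of the Koszul homology of $\gr M$ with respect to the $p^m$-th powers of the variables. This is $O(p^{m\dim M})$ by \cite{Se}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Theorems \ref{thm-support} and \ref{thm-Higgs} give $\dim\tilde H^i\leq e(\xi)$ for a geometric point $\xi$ of $S_i$. The coordinates of $\xi$ generate a field that embeds in $\bC$, so $e(\xi)\leq e_i$. Since $e_j\leq e_i$ for $j\leq i$, Lemma \ref{lem-Betti} gives the second claim.
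\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-CE}]
The variety $\{(z,\xi):z\in\Fl^\xi\}$ is irreducible of dimension $r$ and generically finite over $\g$. So $\dim S_i+(d-i)<r$.

Apply Proposition \ref{prop-tangent} to the cone $V\subset S_i$ in the proof of Theorem \ref{thm-support}. By minimality of $V$, the section $x$ is generically in its smooth locus. So $T\subset\cO(1)^r$ has rank $\dim V$, and $\deg^+T\leq\dim V$. Hence $\dim\tilde H^i<r-(d-i)$. The corollary follows, because the reduction modulo $p$ of the completed homology embeds in the dual of $\tilde H^i$.
\end{proof}

\subsection{Proof of Corollary \ref{cor-ex}}

\subsubsection{Ball quotients}
Put $n=d+1$. The Galois group permutes the factors $\mathfrak{sl}_n$ of $\g_\bC$ transitively, and $e$ is subadditive in the factors. So we must show that $e(\xi)\leq in$ when $\xi\in\mathfrak{sl}_n$ has an eigenspace of dimension at least $n-i\geq2$. The centralizer of $\xi$ in $\mathfrak{gl}_n$ has dimension at least $(n-i)^2+i$.

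Suppose that $\xi$ has $a$ further eigenvalues, of which $a'$ have the same algebraic multiplicity as the given one. Then $a+a'\leq i$. The group $W_L$ permutes eigenvalues of equal multiplicity. The elementary symmetric functions, with the trace removed, give $\nu(\xi)\leq a'+\binom{a+1}2\leq\binom{i+1}2$. Hence
\[
e(\xi)\leq\tfrac12\bigl(n^2-(n-i)^2-i\bigr)+\tbinom{i+1}2=in.
\]

\subsubsection{Orthogonal groups}
Here $\Fl^\xi$ is the variety of isotropic eigenlines in a quadratic space of dimension $n=d+2$. A totally isotropic eigenspace contributes a component of dimension at most $d/2<d-i$. So, if $\xi\in S_i$, its kernel is not totally isotropic and its rank is at most $2j$, where $j=\lfloor i/2\rfloor$.

The elements of rank at most $2j$ form an irreducible variety. Its general member has centralizer $\mathfrak{so}_{n-2j}\times\mathfrak{gl}_1^j$, so $\frac12\dim(\G\cdot\xi)\leq jn-j^2-j$. The group $W_L$ acts by signed permutations of at most $j$ coordinates, so $\nu(\xi)\leq2+4+\dots+2j$. Adding these bounds gives $e(\xi)\leq jn$.

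\subsubsection{Exceptional groups}
A regular element has finitely many fixed points on $\Fl$. So $\xi\in S_i$ is not regular. Hence $L$ is not a torus, and $\frac12\dim(\G\cdot\xi)$ is at most $35$ in type $\mathrm E_6$ and at most $62$ in type $\mathrm E_7$. The groups $W_L$ are listed in \cite{Ho}.

In type $\mathrm E_6$, for $L$ of type $\mathrm A_1$, $2\mathrm A_1$ and $\mathrm A_2$, the group $W_L$ is $W(\mathrm A_5)$, $W(\mathrm B_3)$ and $W(\mathrm A_2)^2.2$ respectively. In each case $\nu\leq20$. In type $\mathrm E_7$ the corresponding groups are $W(\mathrm D_6)$, $W(\mathrm B_4\times\mathrm A_1)$ and $W(\mathrm A_5)\times\{\pm1\}$. In each case $\nu\leq36$.

For the remaining $L$, we have $\dim\z\leq3$ in type $\mathrm E_6$ and $\dim\z\leq4$ in type $\mathrm E_7$. The classification of maximal finite subgroups of $\mathrm{GL}_3(\bQ)$ and $\mathrm{GL}_4(\bQ)$ gives $\nu\leq12$ and $\nu\leq28$, the values for $W(\mathrm B_3)$ and $W(\mathrm F_4)$. Thus $e_i\leq55=78-23$ in type $\mathrm E_6$, and $e_i\leq98=133-35$ in type $\mathrm E_7$. \qed

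\subsection{Proof of Theorem \ref{thm-Siegel}}

\subsubsection{The upper bound}
By Theorem \ref{thm-support}, Proposition \ref{prop-sym} and Lemma \ref{lem-Betti}, it suffices to show that every $\xi\in S_i$ has rank $n\leq2k$. Let $\psi$ be the symplectic form on $V=\bC^{2g}$, and put $Q(v)=\psi(\xi v,v)$. A Lagrangian $H$ lies in $\Fl^\xi$ if and only if $Q|_H=0$.

The image of such an $H$ in $V/\ker\xi$ is $Q$-isotropic, of some dimension $s\leq n/2$. It determines $H\c\operatorname{im}\xi$, which has dimension $t=n-s\geq s$. These images vary in a family of dimension at most $st-\binom{s+1}2\leq\binom t2$. The Lagrangians containing a given isotropic $t$-plane have codimension $tg-\binom t2$. So $\Fl^\xi$ has codimension at least $t(g+1-t)$ for some $t\in[n/2,n]$. If $2k<n\leq g-k$, this is at least $(k+1)(g-k)>i$. Hence $S_i$ has no element of rank between $2k+1$ and $8k$.

Suppose now that $n>8k$. Choose a maximal $\psi$-isotropic subspace $I$ on which $Q$ is nondegenerate. By maximality, $Q$ vanishes on $I^{\perp_\psi}\cap I^{\perp_Q}$, so $n\leq4\dim I$. We may therefore shrink $I$ to have dimension $2k+1$, keeping $Q|_I$ nondegenerate. Rescale $Q$ and degenerate it along a cocharacter attached to $I$. The limit is $Q|_I$ extended by zero. Since $S_i$ is a closed invariant cone, it contains this form of rank $2k+1$, a contradiction.

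\subsubsection{The lower bound}
We use theta series, as in \cite{We}. Let $q=p^m\geq3$. Write a $2k\times g$ matrix $Y$ as two $k\times g$ blocks $Y'$ and $Y''$, and put
\[
P(Y)=\bigl(\wedge^k(Y'+\sqrt{-1}\,Y'')\bigr)^{\otimes(g+1-k)}.
\]
This polynomial is pluriharmonic, and it is nonzero on real matrices of rank $2k$. For a matrix $Y_0$ over $\bZ/q$, the series
\[
\vartheta_{Y_0}(\tau)=\sum_{Y\equiv Y_0\bmod q}P(Y)\exp\bigl(2\pi\sqrt{-1}\operatorname{tr}(Y\tau\,{}^tY)/q\bigr)
\]
is a Siegel modular form for $\Gamma(4q)$ of weight $((g+1)^k,k^{g-k})$. This weight occurs in $\wedge^i\Sym^2\bC^g$, so $\vartheta_{Y_0}$ is a holomorphic $i$-form. As $i<d$, such forms extend to a smooth compactification \cite{FP}. They therefore inject into $H^i(\Gamma(4q),\bC)$.

The finite group $\mathrm O_{2k}(\bZ)$ acts freely on the surjective matrices $Y_0$, and there are $\gg q^{2kg}$ orbits. As $g>2k$, each such $Y_0$ lifts to a surjective integral matrix $Y$. Every integral matrix with the same Gram matrix ${}^tYY$ belongs to $\mathrm O_{2k}(\bZ)Y$. Take one $Y_0$ in each orbit. The Fourier coefficient at ${}^tYY/q$ is then $P(Y)\neq0$ for $\vartheta_{Y_0}$, and is zero for all the other chosen series. So these series are linearly independent, and
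\[
\dim_{\bF_p}H^i(\Gamma(4q),\bF_p)\geq\dim_\bC H^i(\Gamma(4q),\bC)\gg q^{2kg}.
\]
This completes the proof. \qed

\end{document}
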